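\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\FF{{\mathcal F}}
\def\Sing{{\mathcal S}}
\def\OO{{\mathcal O}}
\def\e{{\rm e}}
\def\ii{{\rm i}}
\def\eps{{\varepsilon}}
\def\id{{\rm id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}

\title{Widths of Tongues in the Standard Family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the exponential size of the Arnold tongues of the family
\[f_{a,b}(x):=x+a+\frac{b}{2\pi}\sin(2\pi x)\]
for every fixed $b\in(0,1)$. Let $\alpha$ be any irrational number and let $2h$ be the modulus of the Herman ring of the map with rotation number $\alpha$, with $h=0$ if there is no ring. We prove that the tongues of the fractions $p/q$ satisfying $|\alpha-p/q|\leq q^{-\theta}$, for a fixed $\theta>0$, have width $\exp\bigl(-2\pi hq+o(q)\bigr)$. For all trigonometric polynomials, and more generally for entire lifts of finite type, we prove that exponentially narrow tongues accumulate exactly at the analytically linearizable maps, and we recover the modulus of the ring from finitely many harmonics of the nearby tongues.
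\end{abstract}

\maketitle

\section*{Introduction}

The standard family of Arnold \cite{A1} consists of the circle diffeomorphisms which lift to
\[f_{a,b}(x):=x+a+\frac{b}{2\pi}\sin(2\pi x)\quad\text{with}\quad (a,b)\in\R\times(0,1).\]
The parameters for which the translation number of $f_{a,b}$ is a given rational number $p/q$ form a {\em tongue}. Its section at height $b$ is a compact interval, whose length $\ell_b(p/q)$ is the {\em width} of the tongue. Throughout, fractions are in lowest terms with $q\geq 1$.

Herman \cite{He} observed that all the widths are positive. Their behavior at the tip $b=0$ is also known. For a fixed fraction, Arnold \cite{A2} proved that $\ell_b(p/q)=\OO(b^q)$, and Banerjee \cite{B2} proved that the order is exactly $q$. For the analogous family of degree $2$, the shape of the tips was determined by Banerjee, Buff, Canela and Epstein \cite{BBCE}, using the fact that the complexified maps have finitely many singular values.

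We are interested in the opposite regime, where $b$ is fixed and $q$ tends to infinity. Assume $f_{a,b}$ has an irrational translation number $\alpha$. If the map is analytically conjugate to a rotation, the circle lies in a Herman ring, conformally equivalent to $\{|\im w|<h\}/\Z$ for some $h=h(f_{a,b})>0$. Otherwise, we set $h(f_{a,b}):=0$. Banerjee \cite{B1} proved that along the convergents $p_n/q_n$ of $\alpha$,
\[\limsup_{n\to\infty}\frac1{q_n}\log \ell_b(p_n/q_n)\leq -2\pi h.\]
This inequality holds in the translation family of any analytic circle diffeomorphism. To our knowledge, no matching lower bound was known. We prove one for all $b$ and all $\alpha$.

\begin{theorem}\label{theo:main}
Assume $b\in(0,1)$ and $f_{a,b}$ has an irrational translation number $\alpha$. Fix $\theta>0$. Then, as $q\to\infty$ with $|\alpha-p/q|\leq q^{-\theta}$,
\[\frac1q\log\ell_b(p/q)\longrightarrow -2\pi h(f_{a,b}).\]
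\end{theorem}

When $\theta<1$, there are such fractions for every large denominator. So, on a logarithmic scale, the widths of the tongues of period $q$ converge pointwise to the moduli of the Herman rings. The narrowest tongues are governed by the thickest rings.

\begin{corollary}\label{coro:narrow}
For all $b\in(0,1)$,
\[\lim_{q\to\infty}\frac1q\log\min_p\ell_b(p/q)=-2\pi\sup_{a}h(f_{a,b}).\]
\end{corollary}

These are special cases of results on maps of finite type. Let $\FF$ be the class of entire maps $f$, other than translations, which are real with $f'>0$ on $\R$, satisfy $f(z+1)=f(z)+1$, and have finitely many singular values modulo $\Z$. Let $N(f)$ be the integer part of half that number. If $f-\id$ is a real trigonometric polynomial of degree $D\geq1$ and $f'>0$ on $\R$, then $f\in\FF$ and $N(f)\leq D$ (Lemma \ref{lem:trig}). We define $h(f)$ as above.

For $f\in\FF$, set $f_t:=f+t$. Let $I(p/q)$ be the interval of those $t\in\R$ for which $f_t$ has translation number $p/q$, and let $\ell(p/q)$ be its length. The {\em residue} $R(p/q)$ is the maximum of $|\lambda-1|$, where $\lambda$ ranges over the multipliers of the cycles of $f_t:\R/\Z\to\R/\Z$ with $t\in I(p/q)$.

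\begin{theorem}\label{theo:finitetype}
Assume $f\in\FF$ has an irrational translation number $\alpha$. Set $h:=h(f)$ and $N:=N(f)$, and consider any sequence of fractions $p/q\to\alpha$.
\begin{enumerate}
\item We have $\displaystyle\liminf\frac1q\log\ell(p/q)\geq-2\pi Nh$ and $\log R(p/q)=\log\ell(p/q)+o(q)$.
\item If $|\alpha-p/q|\leq q^{-\theta}$ for some $\theta>0$, then $\displaystyle\limsup\frac1q\log\ell(p/q)\leq-2\pi h$.
\end{enumerate}
In particular, $f$ is analytically linearizable if and only if the widths, or equivalently the residues, decay exponentially in $q$ along some sequence of fractions tending to $\alpha$. In that case they do so along the convergents of $\alpha$.
\end{theorem}

The last assertion is the counterpart for these circle maps of the residue criterion proposed by Greene \cite{Gr} for twist maps.

Both constants in Theorem \ref{theo:finitetype} are sharp. Indeed, for $f(x):=f_{a,b}(Dx)/D$, we have $h(f)=h(f_{a,b})/D$ and $\ell(p/q)=\ell_b(Dp/q)/D$. By Theorem \ref{theo:main}, the rate is $-2\pi Dh(f)$ along denominators prime to $D$, and $-2\pi h(f)$ along multiples of $D$.

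There is nevertheless an exact formula for all $f\in\FF$. In \S\ref{sec:profile}, we attach to each tongue a $1$-periodic function $\sum c_k(p/q)\e^{2\pi\ii kx}$, its {\em profile}, which records the parameter at which each cycle occurs. The range of the profile is $I(p/q)$. Near a linearizable map, profiles are asymptotically trigonometric polynomials of degree at most $N$, and their coefficients determine the modulus of the ring.

\begin{theorem}\label{theo:profile}
In the setting of Theorem \ref{theo:finitetype}(2), assume $h>0$. Then
\[\sum_{|k|>N}\bigl|c_k(p/q)\bigr|\leq \ell(p/q)\,\e^{-2\pi hq+o(q)}\quad\text{and}\quad\max_{1\leq k\leq N}\bigl|c_k(p/q)\bigr|^{1/(kq)}\longrightarrow \e^{-2\pi h}.\]
\end{theorem}

Apart from \cite{B1}, the closest earlier result concerns the quadratic polynomials $\e^{2\pi\ii\alpha}z+z^2$. For them, the asymptotic size of the parabolic point at the convergents of $\alpha$ tends to the conformal radius of the Siegel disk (Ch\'eritat \cite{Ch}, see also \cite{BC}). That proof follows a cycle in the parameter plane and uses the Yoccoz inequality. Recently, the optimality of the Brjuno condition has been obtained for Siegel disks of polynomials \cite{DLZ} and of maps of finite type \cite{X1}, and the proximity of iterates to the identity in rotation domains has been studied in \cite{X2}. We use none of those results. We do use that the lifts are entire, so Blaschke fractions are not covered.

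Our main tool is an inequality of Bernstein type (Proposition \ref{prop:bernstein}). As long as it is exponentially small, $f_t^{\circ q}-\id-p$ grows away from the circle no faster than a trigonometric polynomial of degree $Nq$, and it cannot stay exponentially small up to the boundary of the ring. The proof combines the Wiman--Valiron method (see \cite{Ha}) with a finite time version of Fatou's argument that petals attract singular values. Preliminaries are in \S\ref{sec:finitetype}, and the inequality is stated in \S\ref{sec:near}. In \S\ref{sec:annuli}, we build annuli on which the dynamics is almost a rotation. In \S\ref{sec:boundary}, we show that the iterate moves away from the identity near the boundary of those annuli. In \S\ref{sec:count}, we bound the speed at which it does so. In \S\ref{sec:tongues}, we deduce the theorems.

Appendix \ref{sec:appendix} contains the facts on univalent maps and strips that we need.

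\section*{Notation}

We denote by $D(z,r)$ the open disk of center $z$ and radius $r$, and we set
\[S_H:=\{w\in\C~;~|\im w|<H\}\quad\text{and}\quad \overline S_H:=\{w\in\C~;~|\im w|\leq H\}.\]
A {\em chart of height $H>0$} is a univalent map $\psi:S_H\to\C$ which fixes $0$ and commutes with $w\mapsto w+1$ and with $w\mapsto\bar w$. It restricts to an increasing diffeomorphism of $\R$.

We will consider sequences of fractions $p_n/q_n$ with $q_n\to\infty$. We omit the index $n$ from them and from all objects attached to them. Limits and the symbols $o$ and $\OO$ refer to $n\to\infty$, and assertions are understood to hold for $n$ large enough. A positive sequence $r$ is {\em subexponential} if $|\log r|=o(q)$.

\section{Circle diffeomorphisms of finite type\label{sec:finitetype}}

\subsection{Singular values}

For a nonconstant entire map $f$, the {\em singular set} $\Sing_f$ is the smallest closed subset of $\C$ above whose complement $f$ is a covering map. Thus, any germ of inverse branch of $f$ extends univalently to any simply connected domain avoiding $\Sing_f$. For $f\in\FF$, this set is invariant by $z\mapsto z+1$ and by $z\mapsto\bar z$, and
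\[\card(\Sing_f/\Z)\leq 2N(f)+1.\]
The map induced on $\C/\Z$ is then of finite type in the sense of Epstein \cite{E}. We have $\Sing_{f_t}=\Sing_f+t$ and
\begin{equation}\label{eq:singiter}
\Sing_{f^{\circ m}}\subseteq\bigcup_{0\leq j<m}f^{\circ j}(\Sing_f).
\end{equation}
Note that a map in $\FF$ is not affine, and so is not injective on $\C$.

\begin{lemma}\label{lem:trig}
If $f-\id$ is a real trigonometric polynomial of degree $D\geq1$, then $\card(\Sing_f/\Z)\leq 2D$.
\end{lemma}

\begin{proof}
There are at most $2D$ critical points modulo $\Z$. It is therefore enough to lift smooth compact paths avoiding the critical values. Since $|f'|\geq1$ outside some strip, a partial lift has bounded imaginary part. It also stays away from the critical points. So, it has bounded speed and it extends to a lift of the whole path.
\end{proof}

\subsection{The linearizing chart}

Assume $f\in\FF$ has translation number $\alpha$. A chart $\psi$ is {\em linearizing} if $f\circ\psi(w)=\psi(w+\alpha)$. The number $h(f)$ is the supremum of the heights of linearizing charts, or $0$ if there is none. If $\alpha$ is rational there is none, since otherwise an iterate of $f$ would be a translation. If $\alpha$ is irrational, a linearizing chart is determined by its values $f^{\circ k}(0)+l$ at the points $k\alpha+l$. So, when $h(f)>0$, all linearizing charts are restrictions of a single one,
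\[\Psi:S_{h(f)}\to\C.\]
Its image projects to the Herman ring. We have $h(f)<\infty$ since otherwise $\Psi$, and thus $f$, would be affine.

\subsection{The profile of a tongue\label{sec:profile}}

For real $t$ and $x$,
\begin{equation}\label{eq:dt}
\frac{\partial}{\partial t}f_t^{\circ q}(x)=\sum_{j=0}^{q-1}(f_t^{\circ j})'\bigl(f_t^{\circ(q-j)}(x)\bigr)\geq1.
\end{equation}
So, given $p/q$, there is a unique $\tau(x)\in\R$ such that $f_{\tau(x)}^{\circ q}(x)=x+p$. The function $\tau$ is analytic and $1$-periodic, and $\tau(\R)=I(p/q)$.

Set $T:=f+\tau$. Then $\tau\circ T=\tau$ and $T^{\circ q}=\id+p$, so that $T$ is an increasing analytic diffeomorphism of $\R$. The diffeomorphism
\[\Phi:=\frac1q\sum_{j=0}^{q-1}\bigl(T^{\circ j}-T^{\circ j}(0)\bigr)\]
commutes with $x\mapsto x+1$ and satisfies $\Phi\circ T=\Phi+p/q$. Hence $\tau\circ\Phi^{-1}$ has periods $1$ and $p/q$, and thus period $1/q$. The {\em profile} of the tongue is the $1$-periodic function $P$ defined by
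\[\tau=P(q\Phi),\qquad P(x)=\sum_{k\in\Z}c_k(p/q)\,\e^{2\pi\ii kx}.\]
In particular,
\begin{equation}\label{eq:osc}
c_0(p/q)\in I(p/q)\quad\text{and}\quad\ell(p/q)\leq4\sum_{k\geq1}\bigl|c_k(p/q)\bigr|.
\end{equation}

\section{Iterates close to the identity\label{sec:near}}

From now on, we fix $f\in\FF$, with translation number $\alpha$, and we set $h:=h(f)$ and $N:=N(f)$. A sequence of fractions $p/q$ is {\em admissible} if $q\to\infty$ and both endpoints of $I(p/q)$ tend to $0$. This implies $p/q\to\alpha$. Conversely, if $\alpha$ is irrational, then $t=0$ is the only parameter with translation number $\alpha$ (see \cite{He}), so that any sequence of fractions tending to $\alpha$ is admissible. For the sake of Corollary \ref{coro:narrow}, we also allow $\alpha$ to be rational.

Given an admissible sequence and parameters $t\in I(p/q)$, we set
\[F:=f_t,\qquad g:=F^{\circ q}-p\qquad\text{and}\qquad v:=g-\id.\]
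The function $v$ is entire, $1$-periodic and nonconstant. We also set $K_0:=\R$, and $K_y:=\Psi(\overline S_y)$ for $0<y<h$.

\begin{proposition}\label{prop:bernstein}
Assume $y_0=0$ or $0<y_0<h$. If $\kappa>0$ and $|v|\leq\e^{-\kappa q}$ on $K_{y_0}$ along an admissible sequence, then
\[\kappa\leq2\pi N(h-y_0).\]
\end{proposition}

The proof occupies \S\S\ref{sec:annuli}--\ref{sec:count}. We begin with estimates which hold along any admissible sequence.

\begin{lemma}\label{lem:real}
There are subexponential sequences $\Lambda$ and $r_1$ such that for all $t\in I(p/q)$,
\[\sup_\R|v|\leq q\Lambda\,\ell(p/q)\quad\text{and}\quad\sup_{S_{r_1}}|v|\leq3\Bigl(\sup_\R|v|\Bigr)^{1-1/q}.\]
\end{lemma}

\begin{proof}
We first claim that $\frac1k\log\max_\R(f^{\circ k})'\to0$. If $\alpha$ is irrational, unique ergodicity implies that $\frac1k\log(f^{\circ k})'$ converges uniformly to a constant, which is $0$ since $\int_0^1(f^{\circ k})'=1$. If $\alpha$ is rational, all the cycles of $f$ in $\R/\Z$ have multiplier $1$, since otherwise the translation number of $f_t$ would be constant for $t$ near $0$. The ergodic invariant measures are carried by those cycles. So, $\log f'$ has mean $0$ for every invariant measure, and the claim follows.

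Given $\sigma>0$, choose $k$ with $\max_\R(f^{\circ k})'<\e^{\sigma k}$. This inequality persists for $f_t$ with $t$ near $0$. It follows that
\[\Lambda:=\max\bigl\{(f_t^{\circ j})'(x)~;~x\in\R,\ t\in I(p/q),\ 0\leq j\leq q\bigr\}\geq1\]
is subexponential. Integrating Equation \eqref{eq:dt} from $\tau(x)$ to $t$ yields the first inequality.

Let $C\geq1$ bound $|f''|$ on $\overline S_1$ and set $r_0:=1/(4Cq\Lambda^2)$. Given $z=x+\ii y\in\overline S_{r_0}$, set $e_j:=F^{\circ j}(z)-F^{\circ j}(x)$. As long as $|e_j|\leq1$, we have $\bigl|e_{j+1}-F'(F^{\circ j}(x))e_j\bigr|\leq C|e_j|^2$. By induction on $j\leq q$,
\[|e_j|\leq\Lambda|y|+C\Lambda\sum_{i<j}|e_i|^2\leq\Lambda|y|+4Cq\Lambda^3y^2\leq2\Lambda|y|\leq1.\]
Since $g$ is the lift of a circle homeomorphism and has a real fixed point, $|v|\leq1$ on $\R$. Thus $|v|\leq3$ on $\overline S_{r_0}$. The Three Lines Theorem gives the second inequality with $r_1:=r_0/q$.
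\end{proof}

\section{Building almost invariant annuli\label{sec:annuli}}

Until the end of \S\ref{sec:count}, we work under the assumptions of Proposition \ref{prop:bernstein}. In particular $|v|\leq\e^{-\kappa q}$ on $\R$. We are free to extract subsequences. We fix
\[\delta\in(0,\kappa/24)\quad\text{and we set}\quad\eta:=\e^{-\delta q}.\]

\subsection{Nested sublevel sets}

For $1\leq m\leq q^6$, consider the open set
\[U_m:=\bigl\{z\in\C~;~|v\circ F^{\circ j}(z)|<\eta\text{ for }0\leq j<m\bigr\}.\]

\begin{lemma}\label{lem:absorb}
Let $r$ be subexponential and fix $\delta'>\delta$. Then, for any $z\in\C$ such that $|v|\leq\e^{-\delta'q}$ on $D(z,4r)$, we have $D(z,2r)\subseteq U_m$ for all $m\leq q^6$.
\end{lemma}

\begin{proof}
Set $\eps:=\e^{-\delta'q}$. By the Cauchy estimates, $|v'|<1$ on $D(z,7r/2)$, so that $g$ is injective on this disk. Assume $z_1,z_2\in D(z,3r)$ and $F^{\circ j}(z_1)-F^{\circ j}(z_2)=k\in\Z$ for some $j\leq q$. Then $g(z_1)=g(z_2+k)$, whence
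\[|z_1-(z_2+k)|=|v(z_2)-v(z_1)|\leq2\eps.\]
So, $z_2+k\in D(z,7r/2)$, and $z_1=z_2+k$.

Set $r':=\min(r,1)/2$. It follows that on each disk of radius $r'$ contained in $D(z,3r)$, the map $F^{\circ j}$ is univalent, and its image contains no disk of radius greater than $1/2$. By the Koebe inequality \eqref{eq:koebe},
\[\bigl|(F^{\circ j})'\bigr|\leq2/r'\quad\text{on }D(z,5r/2)\quad\text{for }0\leq j\leq q.\]
If $x\in D(z,2r)$, then $g^{\circ i}(x)\in D(z,5r/2)$ for $i\leq q^6$, since each step has length at most $\eps$. For $i<q^6$ and $j<q$, we therefore have
\[\bigl|v\circ F^{\circ(iq+j)}(x)\bigr|=\bigl|F^{\circ j}\bigl(g^{\circ(i+1)}(x)\bigr)-F^{\circ j}\bigl(g^{\circ i}(x)\bigr)\bigr|\leq2\eps/r'<\eta.\qedhere\]
\end{proof}

Lemmas \ref{lem:real} and \ref{lem:absorb} imply that $U_m$ contains $S_{r_1/2}$. Let $\Omega_m$ be the component of $U_m$ which contains this strip. It is invariant by $z\mapsto z+1$ and by $z\mapsto\bar z$. It is simply connected, by the Maximum Principle applied to the entire functions $v\circ F^{\circ j}$.

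Fix two distinct points $z'$ and $z''$ with $f(z')=f(z'')$. Then $v(z')-v(z'')=z''-z'$, so that $\Omega_m$ omits at least one of them. In particular, $\Omega_m$ is a hyperbolic domain in which $\R$ is a geodesic, and $z\mapsto z+1$ is a hyperbolic isometry with axis $\R$. Hence $\Omega_m$ is the image of a chart $\psi_m$, whose height we denote by $H_m$.

By Lemma \ref{lem:strip}, $H_m$ is nonincreasing with respect to $m$ and $H_m\geq r_1/2$. In addition, the heights $H_m$ are bounded independently of $m$ and $n$. Indeed, charts whose heights tend to infinity converge to the identity, so that their images eventually contain both $z'$ and $z''$. As a consequence, $\log(H_q/H_{q^6})=o(q)$, and we may choose a multiple $m$ of $q$ such that $m+q\leq q^6$ and
\begin{equation}\label{eq:pigeon}
H_m-H_{m+q}\leq H_{m+q}/q^4.
\end{equation}
With this choice, we set
\[\Omega:=\Omega_{m+q},\quad\psi:=\psi_{m+q},\quad H:=H_{m+q}\quad\text{and}\quad d:=H/q^2.\]
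The sequences $H$ and $d$ are subexponential. Extracting a subsequence, we assume that $H$ converges to some $H_\infty\geq0$.

\subsection{The dynamics in the chart}

\begin{lemma}\label{lem:derivative}
We have $\log|\psi'|=o(q)$, uniformly on $\overline S_{H-d}$.
\end{lemma}

\begin{proof}
The distance from a real point to $\partial\Omega$ is at least $r_1/2$, and is bounded from above since $\Omega$ omits $z'+\Z$ or $z''+\Z$. By \eqref{eq:koebe}, the estimate holds on $\R$. By the Distortion Theorem in $D(x,H)$, the ratio $|\psi'(x+\ii y)/\psi'(x)|$ lies between $1/(8q^2)$ and $2q^6$ when $|y|\leq H-d$.
\end{proof}

\begin{lemma}\label{lem:rotation}
If $w,w'\in\overline S_{H-d}$ and $F^{\circ j}\bigl(\psi(w)\bigr)=\psi(w')$ with $0\leq j\leq q$, then
\[w'=w+jp/q+\OO(1/q^2),\]
uniformly with respect to $w$, $w'$ and $j$.
\end{lemma}

\begin{proof}
The set $F^{\circ j}(\Omega)$ is connected, contains $\R$ and lies in $U_m$. So, it lies in $\Omega_m$ and we may define
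\[\phi_j:=\psi_m^{-1}\circ F^{\circ j}\circ\psi:S_H\to S_{H_m}.\]
By Lemma \ref{lem:strip} and Equation \eqref{eq:pigeon}, there are real numbers $\beta_j$ such that
\[\phi_j(w)=w+\beta_j+\OO(1/q^2)\quad\text{on }\overline S_{H-d}.\]
On $\R$, the map $\phi_j\circ\phi_0^{-1}$ is conjugate to $F^{\circ j}$, and so has translation number $jp/q$. Thus $\beta_j-\beta_0=jp/q+\OO(1/q^2)$. The assumption reads $\phi_j(w)=\phi_0(w')$, and the result follows.
\end{proof}

\begin{corollary}\label{coro:limit}
We have $H_\infty\leq h$. If $H_\infty>0$, then $\psi\to\Psi$ locally uniformly on $S_{H_\infty}$.
\end{corollary}

\begin{proof}
Assume $H_\infty>0$. The charts $\psi$ form a normal family, and any limit $\psi_\infty$ is a chart of height $H_\infty$. Lemma \ref{lem:rotation} with $j=1$ yields $f\circ\psi_\infty(w)=\psi_\infty(w+\alpha)$ for real $w$, and thus for all $w\in S_{H_\infty}$. So, $\psi_\infty$ is a linearizing chart.
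\end{proof}

\section{Leaving the identity\label{sec:boundary}}

Set $V:=v\circ\psi$ and
\[L(y):=\log\max_{\im w=y}|V(w)|\quad\text{for }|y|<H.\]
This function is even, convex and negative. Since $V$ is periodic and nonconstant, $L$ is strictly increasing on $[0,H)$.

A priori, the boundary of $\Omega$ could be so complicated that $V$ stays much smaller than $\eta$ on all of $\overline S_{H-d}$. We rule this out, using only that $g$ has $\OO(q)$ singular values modulo $\Z$.

\begin{proposition}\label{prop:boundary}
We have $L(H-d)\geq-24\delta q$.
\end{proposition}

\subsection{A disk without singular values}

\begin{lemma}\label{lem:disk}
There is a point $z\in\Omega$ such that $r:=\dist(z,\partial\Omega)$ is subexponential,
\[D(z,r/32)\subseteq\psi\bigl(\overline S_{H-d}\bigr)\quad\text{and}\quad D(z,10r)\cap\Sing_g=\emptyset.\]
\end{lemma}

\begin{proof}
For integers $k$ with $1\leq k\leq1/(2d)$, set
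\[w_k:=2kd+\ii(H-2d),\quad z_k:=\psi(w_k)\quad\text{and}\quad r_k:=\dist(z_k,\partial\Omega).\]
By \eqref{eq:koebe}, we have $d|\psi'(w_k)|/2\leq r_k\leq8d|\psi'(w_k)|$ and
\[D(z_k,r_k/32)\subseteq\psi\bigl(D(w_k,d)\bigr)\subseteq\psi\bigl(\overline S_{H-d}\bigr).\]
In particular, the disks $D(z_k+l,r_k/32)$, with $l\in\Z$, are pairwise disjoint. By Lemma \ref{lem:derivative}, the radii $r_k$ are uniformly subexponential. So, they belong to $o(q)$ dyadic intervals $[2^i,2^{i+1})$.

Comparing areas, we see that a given point of $\C$ belongs to a bounded number of disks $D(z_k+l,10r_k)$ with $r_k$ in a given dyadic interval. By \eqref{eq:singiter}, $\card(\Sing_g/\Z)=\OO(q)$. So, there are only $o(q^2)$ indices $k$ for which $D(z_k,10r_k)$ meets $\Sing_g$. The total number of indices is $\lfloor q^2/(2H)\rfloor$ and $H$ is bounded. Thus, some index is left.
\end{proof}

\subsection{Crossing the boundary}

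\begin{proof}[Proof of Proposition \ref{prop:boundary}]
Assume the inequality fails along a subsequence, and let $z$ and $r$ be given by Lemma \ref{lem:disk}. Then $|v|\leq\eta^{24}$ on $D(z,r/32)$. By Rouch\'e's Theorem, each point of $D(z,r/100)$ has exactly one preimage by $g$ in $D(z,r/64)$. This defines an inverse branch $\Gamma$ of $g$ satisfying
\[|\Gamma-\id|\leq\eta^{24}\quad\text{on }D(z,r/100).\]
In particular $\Gamma(z)-z=o(r)$ and $\Gamma'(z)\to1$.

Since $D(z,10r)$ avoids $\Sing_g$, the map $\Gamma$ extends univalently to this disk. By the Distortion Theorem, $|\Gamma-\id|=\OO(r)$ on $D(z,9r)$. We apply the Three Circles Theorem with radii $r/100$, $5r$ and $9r$. Since $\log(9/5)/\log900>1/12$, we obtain
\[|\Gamma-\id|\leq\eta^2\e^{o(q)}\leq\eta^{3/2}\quad\text{on }D(z,5r).\]
By Rouch\'e's Theorem again, $\Gamma\bigl(D(z,5r)\bigr)$ contains $D(z,4r)$. Since $v\circ\Gamma=\id-\Gamma$, we have $|v|\leq\eta^{3/2}$ on $D(z,4r)$. By Lemma \ref{lem:absorb}, the disk $D(z,2r)$ lies in $U_{m+q}$, and so in $\Omega$. This contradicts the definition of $r$.
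\end{proof}

\section{Counting separatrices\label{sec:count}}

We now bound the speed at which $L$ increases.

\begin{proposition}\label{prop:speed}
Assume $y_1=0$ or $0<y_1<H_\infty$. If $L(y_1)\leq-\kappa q$, then
\[\kappa-24\delta\leq2\pi N(H_\infty-y_1).\]
\end{proposition}

Arguing by contradiction, we choose $\sigma\in(0,1)$ such that
\begin{equation}\label{eq:sigma}
\kappa-24\delta>(2\pi N+\sigma)(H_\infty-y_1)+\sigma.
\end{equation}
We shall find a place where the iterates of $g$ approximate the flow of an exponential vector field. Each separatrix of this flow will require its own singular value of $F$, and there will be too many separatrices.

\subsection{Selecting a height}

\begin{lemma}\label{lem:select}
There are heights $y_*$ and a subexponential sequence $A\geq(2\pi N+\sigma)q$ such that, locally uniformly with respect to $s\in\R$,
\[0<y_*+s/A<H-d\quad\text{and}\quad L(y_*+s/A)-L(y_*)\longrightarrow s.\]
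\end{lemma}

\begin{proof}
By Proposition \ref{prop:boundary}, the inverse $Y$ of $L$ is defined on $[-\kappa q,-24\delta q]$, with values in $[y_1,H-d]$. Let $A(u)$ be the right derivative of $L$ at $Y(u)$. This is a nondecreasing function of $u$, and $Y(u_2)-Y(u_1)=\int_{u_1}^{u_2}{\rm d}u/A(u)$.

The set where $A(u)<(2\pi N+\sigma)q$ thus has length at most $(2\pi N+\sigma)q(H-y_1)$. By \eqref{eq:sigma}, there is an interval $E$ of length $\sigma q$ on which $A(u)\geq(2\pi N+\sigma)q$. Since $L$ is convex and negative on $[0,H)$, we also have $A(u)\leq\kappa q/d$. So, the variation $\Delta$ of $\log A(u)$ on $E$ is $o(q)$.

Set $B:=\sqrt{q/(1+\Delta)}$, which tends to infinity. The interval $E$ contains at least $\sigma q/(4B)$ non-overlapping intervals of length $2B$. On one of them, say $[u_*-B,u_*+B]$, the variation of $\log A(u)$ is at most $4B\Delta/(\sigma q)=o(1)$. Set $y_*:=Y(u_*)$ and $A:=A(u_*)$. Then
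\[Y(u_*+s)=y_*+\bigl(1+o(1)\bigr)s/A\quad\text{uniformly for }|s|\leq B,\]
which proves the lemma.
\end{proof}

\subsection{The limiting flow}

\begin{lemma}\label{lem:flow}
There are points $w_0$ with $\im w_0=y_*$, numbers $\mu\in\C^*$ and positive numbers $\eps\to0$ with the following properties. Set $\chi(\zeta):=\psi(w_0)+\mu\zeta$ and $G:=\chi^{-1}\circ g\circ\chi$. Then, locally uniformly on $\C$,
\[\chi^{-1}\circ\psi(w_0+\zeta/A)\longrightarrow\zeta\quad\text{and}\quad\frac{G(\zeta)-\zeta}{\eps}\longrightarrow-\ii\e^{-\ii\zeta}.\]
\end{lemma}

\begin{proof}
Let $w_*$ be a point where $|V|$ is maximal on the line $\im w=y_*$. By Lemma \ref{lem:select}, the functions
\[\zeta\mapsto\e^{\ii\zeta}\,\frac{V(w_*+\zeta/A)}{V(w_*)}\]
are eventually defined on any compact set, where their modulus is at most $1+o(1)$. They take the value $1$ at $0$. By Montel's Theorem and the Maximum Principle, they converge to $1$.

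Set $\mu:=\psi'(w_*)/A$. The univalent maps $\zeta\mapsto\bigl(\psi(w_*+\zeta/A)-\psi(w_*)\bigr)/\mu$ are tangent to the identity at $0$ and are defined on disks whose radii tend to infinity. So, they converge to the identity, as do their inverses. By Lemma \ref{lem:derivative}, $|\mu|$ is subexponential, whence $\eps:=|V(w_*)/\mu|\leq\eta/|\mu|\to0$.

Choose $x_0\in[0,2\pi)$ such that $V(w_*)\e^{-\ii x_0}/\mu=-\ii\eps$, and set $w_0:=w_*+x_0/A$. The first limit follows, and so does the second since $G-\id=(v\circ\chi)/\mu$.
\end{proof}

In the coordinate $\e^{\ii\zeta}$, the vector field $-\ii\e^{-\ii\zeta}\,{\rm d}/{\rm d}\zeta$ is constant equal to $1$. The lines $\re\zeta=2\pi k$ are its separatrices: they come from infinity in finite time. For $0\leq k\leq N$, set
\[Q_k:=\bigl\{\zeta\in\C~;~|\re\zeta-2\pi k|<\sigma/8,\ |\im\zeta|<1\bigr\}.\]
Near $\overline Q_k$, the flow is defined for all $s\geq0$ by
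\[\varphi_s(\zeta)=2\pi k-\ii\log\bigl(\e^{\ii\zeta}+s\bigr).\]
For $\zeta\in\overline Q_k$ and $s\in[0,1]$, we have $|\re\varphi_s(\zeta)-2\pi k|\leq\sigma/8$ and $|\im\varphi_s(\zeta)|\leq2$.

Set $J:=\lfloor1/\eps\rfloor$. By Lemma \ref{lem:flow} and the convergence of Euler's method,
\begin{equation}\label{eq:euler}
G^{\circ i}(\zeta)-\varphi_{i\eps}(\zeta)\longrightarrow0\quad\text{uniformly for }\zeta\in Q_k\text{ and }0\leq i\leq J.
\end{equation}

\subsection{Each separatrix requires a singular value}

\begin{lemma}\label{lem:singular}
For $0\leq k\leq N$, the set $\chi(Q_k)$ contains a point $F^{\circ j}(s)$ with $s\in\Sing_F$ and $0\leq j<qJ$.
\end{lemma}

\begin{proof}
By \eqref{eq:singiter}, it is enough to show that $Q_k$ contains a singular value of the entire map $G^{\circ J}$. Assume this fails along a subsequence. By \eqref{eq:euler}, $G^{\circ J}\to\varphi_1$ on $Q_k$. Note that
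\[\varphi_1(2\pi k)=2\pi k-\ii\log2\in Q_k\quad\text{and}\quad\varphi_1'(2\pi k)=1/2.\]
So, the inverse branch of $G^{\circ J}$ sending $G^{\circ J}(2\pi k)$ to $2\pi k$ extends univalently to $Q_k$, and these branches form a normal family. A limit $\Gamma:Q_k\to\C$ satisfies $\Gamma\circ\varphi_1=\id$ near $2\pi k$. By analytic continuation,
\[\e^{\ii\Gamma(\zeta)}=\e^{\ii\zeta}-1\quad\text{for all }\zeta\in Q_k.\]
This is impossible, since the right-hand side vanishes at $2\pi k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:speed}]
Consider the $N+1$ sets $\chi(Q_k)$ and their $N+1$ images by complex conjugation. Since $F$ is real, the conclusion of Lemma \ref{lem:singular} holds for all of them. Since $\card(\Sing_F/\Z)\leq2N+1$, two different members $X$ and $X'$ of this list are visited before time $qJ$ by the same singular orbit, modulo $\Z$. Exchanging them if necessary, there are points $x\in X$ and $x'\in X'$ such that
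\[F^{\circ j}\bigl(g^{\circ i}(x)\bigr)-x'\in\Z\quad\text{with}\quad0\leq i<J\quad\text{and}\quad0\leq j<q.\]
By symmetry, we may assume that $X=\chi(Q_k)$. The set $X'$ is either $\chi(Q_{k'})$ or its conjugate.

By \eqref{eq:euler} and Lemma \ref{lem:flow}, we may write $g^{\circ i}(x)=\psi(w)$ and $x'=\psi(w')$, where $w=w_0+\zeta/A$, where $w'$ is $w_0+\zeta'/A$ or its conjugate, and where
\[|\re\zeta-2\pi k|<\sigma/4,\quad|\re\zeta'-2\pi k'|<\sigma/4,\quad|\im\zeta|<3\quad\text{and}\quad|\im\zeta'|<3.\]
By Lemma \ref{lem:select}, the points $w$ and $w'$ belong to $\overline S_{H-d}$ and
\begin{equation}\label{eq:close}
\bigl|\re(w'-w)\bigr|\leq\frac{2\pi N+\sigma/2}{2\pi N+\sigma}\cdot\frac1q.
\end{equation}
By Lemma \ref{lem:rotation}, $w'-w=jp/q+\OO(1/q^2)$ modulo $\Z$. So, the distance from $jp/q$ to $\Z$ is less than $1/q$, and since $p$ and $q$ are coprime, $j=0$.

Thus $\psi(w)-\psi(w')\in\Z$, whence $w-w'\in\Z$, and $w=w'$ by \eqref{eq:close}. Comparing the real parts, we get $k=k'$. Comparing the signs of the imaginary parts, we get $X'=\chi(Q_{k'})$. So, $X$ and $X'$ are the same member of the list, contrary to our choice.
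\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Proposition \ref{prop:bernstein}]
Assume $y_1=0$ or $0<y_1<\min(y_0,H_\infty)$. By Corollary \ref{coro:limit}, $\psi(\overline S_{y_1})\subseteq K_{y_0}$, so that $L(y_1)\leq-\kappa q$. We apply Proposition \ref{prop:speed} and we let $y_1$ tend to $\min(y_0,H_\infty)$. Since $H_\infty\leq h$, this yields
\[\kappa-24\delta\leq2\pi N\max(H_\infty-y_0,0)\leq2\pi N(h-y_0).\]
The result follows since $\delta>0$ is arbitrarily small.
\end{proof}

\section{Measuring the tongues\label{sec:tongues}}

\subsection{The lower bound}

The following lemma contains Theorem \ref{theo:finitetype}(1).

\begin{lemma}\label{lem:lower}
Along any admissible sequence,
\[\liminf\frac1q\log\ell(p/q)\geq-2\pi Nh\quad\text{and}\quad\log R(p/q)=\log\ell(p/q)+o(q).\]
\end{lemma}

\begin{proof}
Assume $\ell(p/q)\leq\e^{-\kappa'q}$ along a subsequence, with $\kappa'>0$. By Lemma \ref{lem:real}, $|v|\leq\e^{-\kappa q}$ on $\R$ for any $\kappa\in(0,\kappa')$. Proposition \ref{prop:bernstein} with $y_0=0$ yields $\kappa'\leq2\pi Nh$.

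Differentiating the identity $f_{\tau(x)}^{\circ q}(x)=x+p$ and using \eqref{eq:dt}, we get
\[R(p/q)\geq\max_\R|\tau'|\geq\ell(p/q).\]
In the other direction, Lemma \ref{lem:real} and the Cauchy estimates give
\[R(p/q)\leq\frac{3}{r_1}\bigl(q\Lambda\,\ell(p/q)\bigr)^{1-1/q}.\]
This is at most $\ell(p/q)\e^{o(q)}$, since $\ell(p/q)^{-1/q}$ is bounded by the first part.
\end{proof}

\subsection{Extending the profile}

In this subsection, we assume $h>0$. We first need a weak arithmetic property of $\alpha$. Much more is known in many cases (see \cite{Ge} for the standard family), but this property is a direct consequence of Proposition \ref{prop:bernstein}.

\begin{lemma}\label{lem:divisors}
As $k\to+\infty$, we have $\log\dist(k\alpha,\Z)=o(k)$.
\end{lemma}

\begin{proof}
Otherwise, since $\alpha$ is irrational, there are $c>0$ and an admissible sequence with $|\alpha-p/q|\leq\e^{-cq}$. For each $y<h$, we have
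\begin{equation}\label{eq:firstorder}
\Psi^{-1}\circ f_t\circ\Psi(w)=w+\alpha+\frac{t}{\Psi'(w+\alpha)}+\OO(t^2)\quad\text{on }\overline S_y.
\end{equation}
Since $1/\Psi'$ is bounded from below by a positive constant on $\R$, any $t\in I(p/q)$ satisfies $t=\OO(\e^{-cq})$. Iterating \eqref{eq:firstorder}, we get $v=\OO(q\e^{-cq})$ on $K_y$ for each $y<h$. By Proposition \ref{prop:bernstein}, $c/2\leq2\pi N(h-y)$ for all $y<h$, which is absurd.
\end{proof}

We may therefore compute Lindstedt series to any finite order.

\begin{lemma}\label{lem:lindstedt}
Fix $y<h$ and $M\geq2$. There are a real polynomial $\rho$ with $\rho(0)=\alpha$ and $\rho'(0)>0$, and univalent maps $\Psi_t:S_y\to\C$ commuting with $w\mapsto w+1$ and depending holomorphically on $t$ near $0$, such that $\Psi_0=\Psi$ and
\[\Psi_t^{-1}\circ f_t\circ\Psi_t(w)=w+\rho(t)+\OO(t^M)\]
uniformly on any narrower strip.
\end{lemma}

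\begin{proof}
Start with \eqref{eq:firstorder}. Assume that the family has been conjugated to
\[w\mapsto w+\rho(t)+t^j\xi(w)+\OO(t^{j+1}),\]
where $j\geq1$ and $\xi$ is holomorphic and $1$-periodic on a strip wider than $S_y$, and real on $\R$. Let $\xi_0$ be its mean. By Lemma \ref{lem:divisors}, the equation $u(w+\alpha)-u(w)=\xi(w)-\xi_0$ is solved by a Fourier series $u$ which is real on $\R$ and converges on every narrower strip. Conjugating by $\id+t^ju$ replaces $\xi$ by $\xi_0$. We do this for $j=1,\ldots,M-1$. The first step gives $\rho'(0)=\int_0^1{\rm d}w/\Psi'(w)>0$.
\end{proof}

\begin{lemma}\label{lem:extension}
Assume $q\to\infty$ and $|\alpha-p/q|\leq q^{-\theta}$. Fix $y<h$. Then, $\tau$ and $\Phi$ extend holomorphically to $\Psi(S_y)$, where $\tau\to0$ and $\Phi\to\Psi^{-1}$ uniformly. In addition, for $t\in I(p/q)$ and $z\in\Psi(S_y)$,
\begin{equation}\label{eq:vtau}
f_t^{\circ q}(z)-z-p=\OO\bigl(q\,|t-\tau(z)|\bigr).
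\end{equation}
\end{lemma}

\begin{proof}
We may assume $\theta\leq1$. We apply Lemma \ref{lem:lindstedt} on a strip wider than $S_y$, with $M\theta\geq3$. There is a real number $t_*=\OO(q^{-\theta})$ such that $\rho(t_*)=p/q$. For complex $t$ with $|t-t_*|\leq1/q^2$, we have
\[\rho(t)=p/q+\bigl(\rho'(0)+o(1)\bigr)(t-t_*).\]
Given $z\in\Psi(S_y)$, set $w_t:=\Psi_t^{-1}(z)$. By induction on $j\leq q$, the orbit of $z$ stays in the range of the normal form and
\begin{equation}\label{eq:orbit}
\Psi_t^{-1}\bigl(f_t^{\circ j}(z)\bigr)=w_t+j\rho(t)+\OO(j/q^3)=w_t+jp/q+\OO(1/q).
\end{equation}
In particular,
\[\Psi_t^{-1}\bigl(f_t^{\circ q}(z)\bigr)-w_t-p=q\bigl(\rho'(0)+o(1)\bigr)(t-t_*)+\OO(1/q^2).\]
By Rouch\'e's Theorem, this function of $t$ has a unique zero in $D(t_*,1/q^2)$. This zero is simple and is equal to $t_*+\OO(1/q^3)$. It depends holomorphically on $z$, and by uniqueness it is real when $z$ is real. So, it extends $\tau$.

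By \eqref{eq:orbit}, the function $t\mapsto f_t^{\circ q}(z)-z-p$ is $\OO(1/q)$ on $D(t_*,1/q^2)$. Its derivative is thus $\OO(q)$ on the disk of half radius, which contains $\tau(z)$ and $I(p/q)=\tau(\R)$. This proves \eqref{eq:vtau}.

Finally, set $T^{\circ j}(z):=f_{\tau(z)}^{\circ j}(z)$ and $w:=\Psi^{-1}(z)$. By \eqref{eq:orbit},
\[\frac1q\sum_{j=0}^{q-1}\bigl(T^{\circ j}(z)-jp/q\bigr)=w+\frac1q\sum_{j=0}^{q-1}(\Psi-\id)(w+jp/q)+o(1).\]
The last sum is a Riemann sum for the mean of the periodic function $\Psi-\id$, which does not depend on $w$. Subtracting the value at $z=0$, we obtain $\Phi\to\Psi^{-1}$.
\end{proof}

Since Lemma \ref{lem:extension} holds for all $y<h$, the function $P(qw)=\tau\circ\Phi^{-1}(w)$ is eventually holomorphic and bounded by $1$ on $S_y$, for each $y<h$. Consequently, for each $y<h$ and for $q$ large enough,
\begin{equation}\label{eq:ck}
\bigl|c_k(p/q)\bigr|\leq\e^{-2\pi|k|qy}\quad\text{for all }k\in\Z.
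\end{equation}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorems \ref{theo:finitetype} and \ref{theo:main}]
It remains to prove Theorem \ref{theo:finitetype}(2). If $h>0$, it follows from \eqref{eq:osc} and \eqref{eq:ck}; for convergents, this is the bound of \cite{B1}. If $h=0$, it holds because $\ell(p/q)\to0$. By Lemma \ref{lem:trig}, $N(f_{a,b})\leq1$, so that the two bounds coincide in the standard family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:narrow}]
Set $h_{\max}:=\sup_ah(f_{a,b})$. For each $q$, choose a fraction $p/q\in[0,1)$ of minimal width. The corresponding intervals of parameters are disjoint and lie in a bounded set. So, any subsequence has a further subsequence which is admissible for some map $f_{a,b}$. By Lemma \ref{lem:lower}, the lower limit is at least $-2\pi h_{\max}$.

Conversely, let $\omega$ be the number of prime factors of $q$. By inclusion--exclusion, an interval of length $\sqrt q$ contains at least $2^{-\omega}\sqrt q-2^\omega$ integers prime to $q$. This is positive for $q$ large, since $2^\omega=q^{o(1)}$. So, for any irrational $\alpha$ and all large $q$, there is a fraction $p/q$ with $|\alpha-p/q|\leq q^{-1/2}$. By Theorem \ref{theo:main}, the upper limit is at most $-2\pi h_{\max}$.
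\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:profile}]
Note that $N\geq1$ by Theorem \ref{theo:finitetype}, since $h>0$. By \eqref{eq:ck}, the sum over $|k|>N$ is at most $\e^{-2\pi(N+1)hq+o(q)}$. Together with Lemma \ref{lem:lower}, this gives the first assertion.

By \eqref{eq:ck} again, the upper limit in the second assertion is at most $\e^{-2\pi h}$. If the assertion fails, there is $\sigma>0$ such that along a subsequence,
\[\bigl|c_k(p/q)\bigr|\leq\e^{-2\pi kq(h+\sigma)}\quad\text{for }1\leq k\leq N.\]
Choose $y\in(0,h)$ and then $\kappa$ such that
\[2\pi N(h-y)<\kappa<2\pi(N+1)(h-y)<2\pi\sigma.\]
We use the previous bound for $1\leq|k|\leq N$, and for $|k|>N$ we use \eqref{eq:ck} with a height close to $h$. This yields
\[\bigl|P(qw)-c_0(p/q)\bigr|\leq\e^{-\kappa q}\quad\text{on }S_y.\]
Fix $y_0\in(0,y)$. By Lemma \ref{lem:extension}, $\Phi(K_{y_0})\subset S_y$, so that $|\tau-c_0(p/q)|\leq\e^{-\kappa q}$ on $K_{y_0}$. For the parameter $t:=c_0(p/q)\in I(p/q)$, Equation \eqref{eq:vtau} gives $v=\OO(q\e^{-\kappa q})$ on $K_{y_0}$. By Proposition \ref{prop:bernstein}, $\kappa\leq2\pi N(h-y_0)$. Letting $y_0$ tend to $y$, we contradict the choice of $\kappa$.
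\end{proof}

\appendix

\section{Univalent maps and strips\label{sec:appendix}}

\subsection{The theorems of Koebe}

The following facts may be found in \cite{Po}. If $\phi:U\to U'$ is an isomorphism between simply connected proper subdomains of $\C$, then for $w\in U$,
\begin{equation}\label{eq:koebe}
\frac14|\phi'(w)|\dist(w,\partial U)\leq\dist\bigl(\phi(w),\partial U'\bigr)\leq4|\phi'(w)|\dist(w,\partial U).
\end{equation}
The Distortion Theorem states that if $\phi$ is univalent on $D(0,r)$ and $|w|=sr$ with $s<1$, then
\[\frac{1-s}{(1+s)^3}\leq\left|\frac{\phi'(w)}{\phi'(0)}\right|\leq\frac{1+s}{(1-s)^3}.\]
As a consequence, a family of univalent maps on a domain is locally bounded if the values and the derivatives are bounded at points staying in a compact subset. The same holds if all the maps fix two given points, as charts do. A limit is univalent or constant, and a univalent entire map is affine. In particular, a sequence of univalent maps defined on domains exhausting $\C$ converges to the identity if the maps are tangent to the identity at $0$, or if they fix $0$ and $1$.

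\subsection{Maps between strips of close heights}

\begin{lemma}\label{lem:strip}
Assume $\phi:S_H\to S_{H'}$ is holomorphic and commutes with $w\mapsto w+1$ and with $w\mapsto\bar w$. Then $\gamma:=H'-H\geq0$, and there is $\beta\in\R$ such that for $0<d<H$ and $w\in\overline S_{H-d}$,
\[|\phi(w)-w-\beta|\leq2\gamma\left(\frac1d+\frac1H\log\Bigl(1+\frac1d\Bigr)\right).\]
\end{lemma}

\begin{proof}
Write $\phi(w)-w=\beta+\sum_{l\neq0}b_l\e^{2\pi\ii lw}$, with $\beta\in\R$ and $b_{-l}=\bar b_l$. On the line $\im w=y$, the function $\im\bigl(\phi(w)-w\bigr)$ has mean $0$ and is less than $H'-y$. So, $y<H'$ and the mean of its absolute value is at most $2(H'-y)$. Its Fourier coefficient of index $l$ is $\ii b_l\sinh(2\pi ly)$. Letting $y$ tend to $H$, we obtain $\gamma\geq0$ and
\[|b_l|\sinh(2\pi lH)\leq2\gamma\quad\text{for }l\geq1.\]
Since $1/(1-\e^{-x})\leq1+1/x$ for $x>0$, it follows that on $\overline S_{H-d}$,
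\begin{align*}
|\phi(w)-w-\beta|&\leq8\gamma\sum_{l\geq1}\e^{-2\pi ld}\left(1+\frac1{4\pi lH}\right)\\
&\leq8\gamma\left(\frac1{2\pi d}+\frac1{4\pi H}\log\Bigl(1+\frac1{2\pi d}\Bigr)\right).\qedhere
\end{align*}
\end{proof}

\end{document}
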